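\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spe}{sp}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
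\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title{Sen's theorem for $p$-adic local systems on rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $\Z_p$-local system on a quasi-compact and quasi-separated rigid space over an algebraically closed $p$-adic field has vanishing geometric Sen morphism if and only if, on a finite \'etale cover, it comes from the special fibre of a formal model. This confirms an expectation of Howe--Klevdal. The space may have any dimension and may be singular, and the cover that trivializes the local system modulo $2p$ always suffices. It follows that a local system on an irreducible space which is constant on one non-empty open subset is constant near every classical point. Finally, we show that the Lie algebra of the monodromy near a classical point is the rational span of the geometric Sen morphism.
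\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a complete algebraically closed extension $C$ of $\Q_p$, with residue field $k$. By a rigid space we mean a reduced adic space locally of finite type over $C$. We abbreviate ``quasi-compact and quasi-separated'' to qcqs.

For a complete extension $K$ of $\Q_p$, let $G_K$ be its absolute Galois group and $\C_K$ its completed algebraic closure. A $p$-adic representation $V$ of $G_K$ is called \emph{admissible} if $V\otimes_{\Q_p}\C_K$ has a basis of $G_K$-invariant vectors. In \cite{Sen73,Sen80}, Sen determined these representations in the classical situation.

\begin{theo}[Sen]
Assume that $K$ is discretely valued with perfect residue field. The Sen operator of $V$ vanishes if and only if $V$ is admissible, if and only if the inertia group acts on $V$ through a finite quotient.
\end{theo}

The Sen operator has a geometric counterpart, constructed by Pan for curves \cite{Pan} and by Rodr\'iguez Camargo in general \cite{RC}. It attaches to a $\Z_p$-local system $\LL$ on a smooth rigid space $X$ a Higgs field on the pro-\'etale site,
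\[
\theta_{\LL}:\LL\otimes\Oh_X\longrightarrow \LL\otimes\Oh_X\otimes_{\OO_X}\Omega^1_X(-1),
\]
called the geometric Sen morphism. In \cite[\S 4.3]{HK}, Howe and Klevdal suggest the conjecture that Sen's theorem persists in this setting: over $C$, the vanishing of the geometric Sen morphism should be equivalent to being potentially unramified. We use the following global form of this notion. If $\fr X$ is a formal model of $X$, finite \'etale covers of $\fr X_k$ lift uniquely to $\fr X$. Taking generic fibres gives a functor $\spe^*$ from local systems on $\fr X_k$ to local systems on $X$.

\begin{definition}\label{DefUnramified}
A $\Z_p$-local system $\LL$ on a qcqs rigid space $X$ is \emph{unramified} if $\LL\cong\spe^*\MM$ for some formal model $\fr X$ of $X$ and some $\Z_p$-local system $\MM$ on $\fr X_k$. It is \emph{potentially unramified} if it becomes unramified on a surjective finite \'etale cover of $X$.
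\end{definition}

Our main result proves the expected equivalence, with an explicit cover and without assuming smoothness. Let $X^{\sm}$ denote the smooth locus of $X$.

\begin{theo}[Theorem \ref{TheoMain}]\label{TheoIntroMain}
Let $\LL$ be a $\Z_p$-local system on a qcqs rigid space $X$. The following are equivalent.
\begin{enumerate}
\item The geometric Sen morphism of $\LL|_{X^{\sm}}$ is zero.
\item $\LL$ is constant on some non-empty open subset of each connected component of $X^{\sm}$.
\item $\LL$ is constant in a neighbourhood of every point of $X(C)$.
\item $\LL$ is potentially unramified.
\item $\LL$ becomes unramified on the cover of $X$ parametrizing bases of $\LL/2p$.
\end{enumerate}
\end{theo}

When a semistable model is available, no other model is needed.

\begin{theo}[Theorem \ref{TheoSemistable}]\label{TheoIntroSemistable}
Let $\fr X$ be a qcqs strictly semistable formal scheme over $\OO_C$, with generic fibre $X$. Then $\spe^*$ is an equivalence from the $\Z_p$-local systems on $\fr X_k$ that are trivial modulo $2p$, to the $\Z_p$-local systems $\LL$ on $X$ that are trivial modulo $2p$ and satisfy $\theta_{\LL}=0$.
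\end{theo}

We now describe the proof. There are two difficulties. A local system over $C$ need not be defined over any discretely valued field, so the arithmetic theory does not apply to it. Moreover, one formal model has to serve for infinitely many finite covers at once, while the existence of semistable models is unknown.

We begin at a single point. A period matrix bounds the differents of the cyclic extensions that occur between levels $p^n$ and $p^{2n}$. An inequality of the type found by Hyodo turns this bound into a contraction, which forces the differents of all deep layers to vanish. Thus, if $\theta_{\LL}=0$ and $\LL/2p$ is trivial, there is no inertia at Gauss points.

Next we pass from points to open sets. Using Kummer theory on polyannuli, we show that such a local system is constant on the inverse image in $\mathbb{G}_m^d$ of any convex open subset of $\R^d$. Up to a divisor, the formal fibres of a semistable model have this shape. This gives Theorem \ref{TheoIntroSemistable}.

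The last step is descent. Temkin's altered local uniformization gives semistable models \'etale locally on a smooth space. We return to $X$ by taking norms of blow-up ideals, using that $1+2pM_r(\Z_p)$ is torsion-free. For singular $X$ we argue by induction on the dimension, and compare $\LL$ with an unramified local system on a small tube around the singular locus.

Our second result is the analogue of Sen's description of the Lie algebra of inertia. Suppose that $X$ is smooth, connected and qcqs, and let $x\in X(C)$. For a connected quasi-compact open neighbourhood $U$ of $x$, let $G_U\subset\GL(\LL_x)$ be the monodromy group of $\LL|_U$, with Lie algebra $\fr g_U$. Let $\fr s_U\subset\fr g_U$ be the smallest $\Q_p$-subspace in which $\theta_{\LL}$ takes its values on the associated $G_U$-cover of $U$. Put $\fr g_x=\bigcap_U\fr g_U$.

\begin{theo}[Theorem \ref{TheoLie}]\label{TheoIntroLie}
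For all sufficiently small $U$ one has $\fr g_x=\fr g_U=\fr s_U$. For every $x$, the conjugates of $\fr g_x$ under $G_X$ span $\fr s_X$.
\end{theo}

\begin{remark}
\begin{enumerate}
\item Every finite \'etale cover splits near a classical point. Conditions (2) and (3) of Theorem \ref{TheoIntroMain} ask for one neighbourhood on which all the $\LL/p^n$ are constant.
\item Any local system with finite monodromy has $\theta_{\LL}=0$, so a finite cover is necessary. For $p=2$, the sign character of the cover $\sqrt t$ of the circle $|t|=1$ shows that $2p$ cannot be replaced by $p$.
\item The results apply to torsors under a compact $p$-adic Lie group, by choosing a faithful representation. They apply \'etale locally to $\Q_p$-local systems, by choosing a lattice.
\item We only consider algebraically closed base fields. We make no claim about the conjectures of \cite{HK} over discretely valued fields.
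\end{enumerate}
\end{remark}

The paper is organized as follows. Section \ref{SectionRamification} contains the ramification estimates. In Section \ref{SectionFibres} we study local systems on formal fibres and prove Theorem \ref{TheoIntroSemistable}. In Section \ref{SectionGlobal} we carry out the descent, prove Theorem \ref{TheoIntroMain}, compare it with earlier work, and deduce Theorem \ref{TheoIntroLie}.

\subsection*{Notation}
Valuations on fields are real-valued and normalized by $v(p)=1$. The valuation of a matrix is the minimum of those of its entries. We fix compatible roots of unity in $C$ and omit Tate twists. We also fix elements $p^a\in C$ for $a\in\Q$. Local systems are $\Z_p$-local systems of constant rank $r$, unless otherwise stated.

For a reduced affinoid algebra $A$ we write $\widetilde A=A^\circ/A^{\circ\circ}$. Let $x$ be a closed point of $\Spec\widetilde A$, and let $f_1,\dots,f_l\in A^\circ$ lift generators of its ideal. The \emph{formal fibre} $\tube{x}$ is the union over $a\in\Q_{>0}$ of the rational subsets $\{|f_1|,\dots,|f_l|\le|p^a|\}$ of $\Spa A$. A formal scheme is \emph{strictly semistable} if, locally, it is \'etale over some $\Spf\OO_C\langle t_0,\dots,t_d\rangle/(t_0\cdots t_l-\pi)$ with $0\neq\pi\in\OO_C$.

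\section{Ramification of admissible representations}\label{SectionRamification}

In this section $K$ is any complete extension of $\Q_p$. Our goal is Corollary \ref{CorGauss}, which is the pointwise input for the rest of the paper. The arguments follow ideas of Tate \cite{Tate}, Sen \cite{Sen73} and Hyodo \cite{Hyodo}. We give them in full because our valuations are not discrete.

\subsection{The norm of the trace}

For a finite extension $L/K$ we put
\[
\delta(L/K)=\inf_{x\in L^\times}\bigl(v(\Tr_{L/K}x)-v(x)\bigr)=-\sup\{v(z):z\in L,\ \Tr_{L/K}z=1\}.
\]
This is a non-negative real number, which plays the role of the logarithmic different.

\begin{lem}\label{LemTrace}
\begin{enumerate}
\item For finite extensions $M/L/K$ one has $\delta(M/K)=\delta(M/L)+\delta(L/K)$.
\item If $L/K$ and $M/K$ are finite Galois, then $\delta(LM/K)\le\delta(L/K)+\delta(M/K)$.
\item If $L/K$ is cyclic of degree $p$ with generator $\sigma$, then for all $x\in L$
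\[
v(\sigma x-x)\ge v(x)+\frac{\delta(L/K)}{p-1}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the inequality $\ge$ follows from the transitivity of the trace. For the opposite inequality, multiply an element of trace one for $M/L$ by an element of trace one for $L/K$.

An element of trace one for $L/(L\cap M)$ has trace one for $LM/M$. Hence $\delta(LM/M)\le\delta(L/L\cap M)\le\delta(L/K)$, and (2) follows from (1).

In (3) we may assume that $x\notin K$. If $f$ is the minimal polynomial of $x$, Euler's formula gives $\Tr_{L/K}(x^{p-1}/f'(x))=1$. The elements $\sigma^ix-x$ with $0<i<p$ have the same valuation, since each $\sigma^i$ generates the Galois group. Therefore $\delta(L/K)\le(p-1)(v(\sigma x-x)-v(x))$.
\end{proof}

The next lemma is a weak form, valid for any $K$, of Hyodo's inequality for discretely valued fields \cite{Hyodo}.

\begin{lem}\label{LemGrowth}
Let $L_2/K$ be cyclic of degree $p^2$, with intermediate field $L_1$. Put $\delta_1=\delta(L_1/K)$ and $\delta_2=\delta(L_2/L_1)$. Then $\delta_2\ge\min(\frac12,\frac32\delta_1)$.
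\end{lem}

\begin{proof}
Assume that $\delta_2<\frac12$, and take $\epsilon>0$ with $\delta_2+\epsilon<\frac12$. Let $\sigma$ generate $\Gal(L_2/K)$ and put $\tau=\sigma^p$. Choose $z\in L_2$ with $\Tr_{L_2/L_1}z=1$ and $v(z)\ge-\delta_2-\epsilon$. Put
\[
u=-\sum_{i=0}^{p-1}i\,\tau^iz,\qquad\text{so that}\qquad\tau u-u=1-pz.
\]
We have $-\sum_i iT^i\equiv T(T-1)^{p-2}\pmod p$. Lemma \ref{LemTrace} (3) therefore gives
\begin{equation}\label{eqBoundu}
v(u)\ge v(z)+\frac{p-2}{p-1}\delta_2\ge-\frac{\delta_2}{p-1}-\epsilon .
\end{equation}
Let $b=\sigma u-u$ and $b_1=\Tr_{L_2/L_1}(zb)$. Since $(\tau-1)b=-p(\sigma-1)z$, the difference $b_1-b=\sum_i\tau^i(z)(\tau^ib-b)$ has valuation at least $1-2\delta_2-2\epsilon>0$. Modulo elements of positive valuation we obtain
\[
\Tr_{L_1/K}b_1\equiv\sum_{i=0}^{p-1}\sigma^ib=\tau u-u\equiv1.
\]
It follows that $v(b_1)\le-\delta_1$, and hence that $v(b)\le-\delta_1$. By \eqref{eqBoundu}, the element $y=b/u=\sigma(u)/u-1$ satisfies
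\begin{equation}\label{eqBoundy}
0\le v(y)\le\frac{\delta_2}{p-1}-\delta_1+\epsilon .
\end{equation}
As $\epsilon$ is arbitrarily small, $\delta_2\ge(p-1)\delta_1$. This proves the lemma for odd $p$.

Let $p=2$, and write $\Nm$ and $\Tr$ for the norm and trace of $L_2/L_1$. Then
\[
\frac{\sigma(\Nm u)}{\Nm u}-1=\Tr y+\Nm y.
\]
The left side has valuation at least $\delta_1$ by Lemma \ref{LemTrace} (3), and $v(\Tr y)\ge\delta_2\ge\delta_1$. Thus $2v(y)=v(\Nm y)\ge\delta_1$. Now \eqref{eqBoundy} gives $\delta_2\ge\frac32\delta_1-\epsilon$, and we let $\epsilon$ tend to zero.
\end{proof}

\subsection{Period matrices}

We use Ax's estimate \cite{Ax} in the following form. If $L/K$ is finite and $x\in\C_K$ satisfies $v(gx-x)\ge a$ for all $g\in G_L$, there is $y\in L$ with $v(x-y)\ge a-p/(p-1)^2\ge a-2$.

\begin{lem}\label{LemCyclic}
Let $m\ge5$ and let $\chi:G_K\to\Z/p^m$ be a continuous surjection. Let $L_j$ be the extension cut out by $\chi\bmod p^j$. Suppose that some $x\in\C_K$ satisfies $gx-x\equiv\chi(g)\pmod{p^m\OO_{\C_K}}$ for all $g\in G_K$. Then
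\[
\delta(L_m/K)\le2\qquad\text{and}\qquad\delta(L_1/K)\le(2/3)^{m-5}\,\delta(L_m/K).
\]
\end{lem}

\begin{proof}
By Ax's estimate there is $y\in L_m$ with $v(x-y)\ge m-2$. If $\chi(\sigma)=1$, then $\sigma y-y=1+e$ with $e\in L_m$ and $v(e)\ge m-2$. Taking traces gives $\Tr_{L_m/K}e=-p^m$, which proves the first inequality.

Put $\delta_j=\delta(L_j/L_{j-1})$. By Lemma \ref{LemGrowth} and induction, $\delta_j\ge\min(\frac12,(\frac32)^{j-1}\delta_1)$. Summing over the last five layers, we find
\[
2\ge\delta(L_m/K)\ge5\min\bigl(\tfrac12,(\tfrac32)^{m-5}\delta_1\bigr).
\]
The minimum cannot be $\frac12$, and the second inequality follows.
\end{proof}

\begin{prop}\label{PropDifferent}
Let $\rho:G_K\to\GL_r(\Z_p)$ be admissible, and let $K_n$ be the extension cut out by $\rho\bmod p^n$. Then $\delta(K_{n+1}/K_n)=0$ for all large $n$.
\end{prop}

\begin{proof}
By hypothesis there is $B\in\GL_r(\C_K)$ with $\rho(g)g(B)=B$ for all $g\in G_K$. Choose an integer $c\ge0$ with $v(B),v(B^{-1})\ge-c$. Let $n\ge2c+7$ and put $m=n-2c-2$.

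For $g\in G_{K_n}$ we have $v(g(B)-B)\ge n-c$. Ax's estimate gives $B_n\in M_r(K_n)$ with $v(B-B_n)\ge n-c-2$. Then $B_nB^{-1}\equiv1\pmod{p^m}$. Hence $B_n$ is invertible, and $P=BB_n^{-1}$ is congruent to $1$ modulo $p^m$. Write $\rho(g)=1+p^n\chi(g)$ for $g\in G_{K_n}$. The relation $\rho(g)g(P)=P$ gives
\[
g(-p^{-n}P)-(-p^{-n}P)=\chi(g)g(P)\equiv\chi(g)\pmod{p^m}.
\]
Since $m\le n$, the entries of $\chi\bmod p^m$ are homomorphisms $G_{K_n}\to\Z/p^m$, and they factor through $\Gal(K_{n+m}/K_n)$. An entry that is non-zero modulo $p$ is surjective, so Lemma \ref{LemCyclic} applies to it. The field $K_{n+1}$ is the compositum of the extensions cut out by the entries of $\chi\bmod p$.

Put $d_n=\delta(K_{n+1}/K_n)$ and $D_n=\sum_{i\ge n}d_i\in[0,\infty]$. Lemmas \ref{LemTrace} and \ref{LemCyclic} show that
\[
d_n\le r^2(2/3)^{n-2c-7}\min(2,D_n).
\]
In particular the $D_n$ are finite. They are non-increasing, so for $N\ge2c+7$
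\[
D_N\le D_N\cdot r^2\sum_{n\ge N}(2/3)^{n-2c-7}.
\]
For large $N$ this forces $D_N=0$.
\end{proof}

By a \emph{Gauss field} we mean the completion of $C(t_1,\dots,t_d)$ for the Gauss valuation.

\begin{cor}\label{CorGauss}
Let $K$ be a Gauss field and $\rho:G_K\to1+2pM_r(\Z_p)$ an admissible representation. Then $\rho$ is trivial on the inertia group.
\end{cor}

\begin{proof}
The field $K$ has divisible value group, and it is stable by the theorem of Grauert--Remmert \cite[\S\S 3.6, 5.3.2]{BGR}. The same holds for $K_n$. Thus the residue extension of $K_{n+1}/K_n$ has degree $[K_{n+1}:K_n]$, and a basis of it lifts to an orthonormal basis $(b_i)$. We get $\delta(K_{n+1}/K_n)=\min_iv(\Tr b_i)$, and the trace reduces to the trace of the residue extension. Hence $\delta(K_{n+1}/K_n)=0$ if and only if the residue extension is separable, that is, if and only if $K_{n+1}/K_n$ is unramified.

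By Proposition \ref{PropDifferent}, the image of inertia is finite. It is trivial because $1+2pM_r(\Z_p)$ is torsion-free.
\end{proof}

\section{Local systems over formal fibres}\label{SectionFibres}

The goal of this section is Theorem \ref{TheoIntroSemistable}. We first recall the geometric Sen morphism. Then we prove a constancy theorem on certain open subsets of a torus, and apply it to the formal fibres of a semistable model.

\subsection{The geometric Sen morphism}

\begin{theo}[{\cite[\S 3.2, Theorems 3.3.2 and 3.3.4]{RC}, \cite[\S 4]{Heuer}}]\label{TheoSenMorphism}
Let $X$ be a smooth rigid space. Each finite locally free $\Oh_X$-module $\mathcal F$ on the pro-\'etale site has a canonical Higgs field $\theta_{\mathcal F}:\mathcal F\to\mathcal F\otimes_{\OO_X}\Omega^1_X$ with the following properties.
\begin{enumerate}
\item It is functorial in $\mathcal F$ and compatible with pullback along morphisms of smooth rigid spaces.
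\item It vanishes if and only if $\mathcal F\cong E\otimes_{\OO_X}\Oh_X$ for a vector bundle $E$ on $X$.
\item \'Etale locally on $X$ there is a Higgs bundle $(E,\theta_E)$ such that $(\mathcal F,\theta_{\mathcal F})$ and $(E,\theta_E)\otimes\Oh_X$ become isomorphic on a pro-\'etale cover.
\end{enumerate}
Moreover, let $\widetilde X\to X$ be a pro-\'etale torsor under a compact $p$-adic Lie group $G$. There is a $G$-invariant section $\theta_{\widetilde X}$ of $\Lie G\otimes_{\Q_p}\Oh_X\otimes\Omega^1_X$ over $\widetilde X$, functorial in $X$, $G$ and $\widetilde X$, which induces the Higgs field of each local system associated with a representation of $G$.
\end{theo}

We write $\theta_{\LL}$ for the Higgs field of $\LL\otimes\Oh_X$. It is zero when $\LL$ is constant.

\begin{lem}\label{LemIdentity}
If $X$ is smooth and connected, and $\theta_{\LL}$ vanishes on a non-empty open subset, then $\theta_{\LL}=0$.
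\end{lem}

\begin{proof}
Take an \'etale covering by connected affinoids $V_i$ carrying Higgs bundles $(E_i,\theta_i)$ as in Theorem \ref{TheoSenMorphism} (3). On an open subset of $V_i$, the field $\theta_{\LL}$ vanishes if and only if $\theta_i$ does. A section of a vector bundle on a smooth connected affinoid that vanishes on a non-empty open subset is zero. So if $\theta_{\LL}$ vanishes on an open subset meeting the image of $V_i$, it vanishes on that whole image. These images are open and cover the connected space $X$.
\end{proof}

\subsection{Convex domains in a torus}

Let $t_1,\dots,t_d$ be the coordinates of $\mathbb G_m^d$. A \emph{box} is a product $Q=\prod_i[a_i,b_i]$ with $a_i<b_i$ rational. It defines a closed polyannulus $P_Q=\{a_i\le v(t_i)\le b_i\}$. For $f=\sum_jc_jt^j\in\OO(P_Q)$ and $s\in Q$, put
\[
v_s(f)=\min_j\bigl(v(c_j)+\langle j,s\rangle\bigr),\qquad v_Q(f)=\min_{s\in Q}v_s(f).
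\]
The second minimum is attained at a vertex of $Q$. For $s\in\Q^d$, the valuation $v_s$ defines a point $\eta_s$ of $\mathbb G_m^d$. Its completed residue field is a Gauss field in the variables $t_i/p^{s_i}$.

\begin{lem}\label{LemKummer}
Let $Q'$ be a box in the interior of a box $Q$. A $\Z/p$-torsor over $P_Q$ that is unramified at $\eta_s$ for each vertex $s$ of $Q$ is trivial over $P_{Q'}$.
\end{lem}

\begin{proof}
Line bundles on $P_Q$ are trivial \cite[Theorem 3.25]{vdP}. So the torsor is given by $y^p=f$ for a unit $f$, which we may change by $p$-th powers. A unit has the form $ct^j(1+h)$ with $c\in C^\times$ and $v_Q(h)>0$. If $j\notin p\Z^d$, the residue extension at any vertex is inseparable. Hence we may assume that $f=1+h$.

Put $\lambda=p/(p-1)$. We claim that if $v_Q(h)\ge\mu$ with $0<\mu<\lambda$, then we can change $f$ so that $v_Q(h)\ge\mu':=1+\mu/p$. Note that $\mu<\mu'<\lambda$. Write $h=h_1+\sum_jc_{pj}t^{pj}$, where no exponent of $h_1$ lies in $p\Z^d$, and put $b=\sum_jc_{pj}^{1/p}t^j$. Then $v_Q(b)\ge\mu/p$, and the multinomial formula gives
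\[
(1+b)^p=1+\sum_jc_{pj}t^{pj}+e,\qquad v_Q(e)\ge\mu'.
\]
Consequently
\[
f':=\frac f{(1+b)^p}=1+\frac{h_1-e}{(1+b)^p},
\]
and it suffices to show that $v_Q(h_1)\ge\mu'$.

Suppose not. Choose a vertex $s$ with $v_s(h_1)<\mu'$, and $c\in C$ with $v(c)=v_s(h_1)$. At $\eta_s$ we have $f'=1+cw$, where $\overline w$ is the reduction of $h_1/c$. This is a non-zero Laurent polynomial with no exponent in $p\Z^d$, so it is not a $p$-th power in the residue field. Since $v(c)<\lambda$, the substitution $y=1+c^{1/p}z$ turns $y^p=f'$ into a monic integral equation with reduction $\overline z^p=\overline w$. The residue extension is then inseparable, contrary to the hypothesis. This proves the claim.

The iterates of $\mu\mapsto1+\mu/p$ tend to $\lambda$. Let $\epsilon>0$ be the distance from $Q'$ to the boundary of $Q$. We may thus assume that $v_Q(h)>\max(0,\lambda-\epsilon)$. Dividing $f$ by its constant term, we may also assume that $h$ has no constant term. The valuation of a non-constant monomial increases by at least $\epsilon$ from $Q$ to $Q'$. Hence $v_{Q'}(h)>\lambda$, and the binomial series for $(1+h)^{1/p}$ converges on $P_{Q'}$.
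\end{proof}

For a convex open subset $\Delta\subset\R^d$, let $U_\Delta$ be the union of the $P_Q$ with $Q\subset\Delta$. It is a connected open subset of $\mathbb G_m^d$.

\begin{prop}\label{PropConvex}
A local system $\LL$ on $U_\Delta$ with $\LL/2p$ trivial and $\theta_{\LL}=0$ is constant.
\end{prop}

\begin{proof}
Let $s\in\Delta\cap\Q^d$, and let $K$ be the completed residue field at $\eta_s$. By Theorem \ref{TheoSenMorphism} (2), $\LL\otimes\Oh\cong E\otimes\Oh$ for a vector bundle $E$. Taking fibres at the $\C_K$-point above $\eta_s$ shows that the representation of $G_K$ on the stalk of $\LL$ is admissible. It is unramified by Corollary \ref{CorGauss}.

The monodromy group of $\LL$ is a pro-$p$ group. If it is non-trivial, it has a quotient of order $p$. This gives a connected $\Z/p$-torsor $Y\to U_\Delta$ that is unramified at all these points $\eta_s$.

Cover $\Delta$ by the interiors $\Delta_i$ of boxes contained in $\Delta$. By Lemma \ref{LemKummer}, $Y$ is trivial over each $U_{\Delta_i}$. The intersection $U_{\Delta_i}\cap U_{\Delta_j}=U_{\Delta_i\cap\Delta_j}$ is empty or connected, so the transition functions are constant. They define a $\Z/p$-torsor on the contractible space $\Delta$, and hence form a coboundary. Thus $Y$ is trivial, a contradiction.
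\end{proof}

\subsection{Extension to formal models}

We say that a formal model is \emph{normalized} if its affine opens have the form $\Spf A^\circ$. Since $C$ is algebraically closed, this is equivalent to having reduced special fibre, and each model of a reduced qcqs space is dominated by a normalized one, see \cite[\S 6.4]{BGR}. We freely use Raynaud's theory of formal models \cite{BL}.

\begin{lem}\label{LemFormal}
\begin{enumerate}
\item The pullback of an unramified local system along a morphism of qcqs rigid spaces is unramified.
\item For a normalized model, $\spe^*$ is fully faithful.
\item If a qcqs space $X$ is a finite union of quasi-compact opens on which $\LL$ is unramified, then $\LL$ is unramified.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because a morphism extends to formal models after blowing up the source.

Let $\fr Y_1$ and $\fr Y_2$ be finite \'etale over a normalized model $\fr X$. Then $\fr Y_1\times_{\fr X}\fr Y_2$ has reduced special fibre, so it is normalized. Every idempotent on its generic fibre therefore extends to it. Applying this to the graph of a morphism gives (2).

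For (3), choose a normalized model of $X$ in which the given opens come from open formal subschemes dominating the given models. The local extensions of $\LL$ glue by (2).
\end{proof}

\begin{lem}\label{LemCriterion}
Let $U=\Spa A$ be a smooth affinoid. A local system $\LL$ on $U$ comes from $\Spec\widetilde A$ if and only if it is constant on each formal fibre of $U$.
\end{lem}

\begin{proof}
A finite \'etale cover of $\Spf A^\circ$ splits over the completion at each closed point, and hence over each formal fibre. This proves necessity, and does not use smoothness.

Conversely, let $\Spa B\to U$ be the torsor of bases of $\LL/p^n$, with group $H=\GL_r(\Z/p^n)$. Let $y$ be a closed point of $\Spec\widetilde B$, with image $x$ in $\Spec\widetilde A$. By Bosch's theorem \cite[Satz 6.1]{Bosch}, the formal fibres of a reduced equidimensional affinoid over $C$ are connected. So $\tube{y}$ lies in a single sheet of the trivial torsor over $\tube{x}$, and no element $h\ne1$ of $H$ fixes $y$.

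Every maximal ideal of $B^\circ$ contains $B^{\circ\circ}$. Thus $H$ acts freely on the maximal ideals of $B^\circ$, and $B^\circ$ is a Galois extension of $(B^\circ)^H=A^\circ$ with group $H$ \cite[Theorem 1.3]{CHR}. In particular it is finite \'etale. Hence each $\LL/p^n$ comes from $\Spec\widetilde A$. These extensions are compatible by Lemma \ref{LemFormal} (2).
\end{proof}

\begin{theo}\label{TheoSemistable}
Let $\fr X$ be a qcqs strictly semistable formal scheme with generic fibre $X$. Then $\spe^*$ is an equivalence from the local systems on $\fr X_k$ that are trivial modulo $2p$, to the local systems $\LL$ on $X$ that are trivial modulo $2p$ and satisfy $\theta_{\LL}=0$.
\end{theo}

\begin{proof}
The model $\fr X$ is normalized, so $\spe^*$ is fully faithful. A local system in its image is constant on formal fibres, and has zero Sen morphism by Lemma \ref{LemIdentity}.

Let $\LL$ be trivial modulo $2p$ with $\theta_{\LL}=0$. \'Etale maps of formal schemes induce isomorphisms on formal fibres. Each formal fibre $F$ of $\fr X$ is therefore an open unit polydisc, or has the form
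\[
\{(t_0,\dots,t_d):t_0\cdots t_l=\pi,\ |t_i|<1\text{ for all }i\}
\]
with $l\ge1$ and $v(\pi)>0$. The complement in $F$ of the divisor $t_1\cdots t_d=0$ is $U_\Delta$, where $\Delta=\R_{>0}^d$ in the first case and
\[
\Delta=\{s\in\R_{>0}^d:s_1+\dots+s_l<v(\pi)\}
\]
in the second. By Proposition \ref{PropConvex}, $\LL$ is constant on $U_\Delta$. A smooth connected rigid space remains connected after removing a divisor \cite[\S 2]{Conrad}. Applying this to the connected finite \'etale covers of $F$, we see that $\LL$ is constant on $F$.

By Lemma \ref{LemCriterion}, $\LL$ extends over each affine open of $\fr X$. By full faithfulness, the extensions glue to a local system that is trivial modulo $2p$.
\end{proof}

\section{Sen's theorem over rigid spaces}\label{SectionGlobal}

In this last section we remove the hypothesis of semistability, first for smooth spaces and then in general. We then derive the consequences for monodromy groups.

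\subsection{Descent along \'etale maps}

\begin{lem}\label{LemGalois}
Let $V=\Spa B\to U=\Spa A$ be a torsor under a finite group $H$, with $U$ a smooth affinoid. Let $\LL$ be a local system on $U$ that is trivial modulo $2p$. If $\LL|_V$ is unramified, so is $\LL$.
\end{lem}

\begin{proof}
We may assume that $\LL|_V$ comes from the blow-up of $\Spf B^\circ$ in an open ideal $I=(b_1,\dots,b_l)$. Consider the coefficients $a\in A^\circ$ of the polynomial
\[
\prod_{h\in H}\bigl(h(b_1)T_1+\dots+h(b_l)T_l\bigr).
\]
By Gauss's lemma, at each point of $V$ one has
\[
\max_a|a|=\prod_{h\in H}\max_i|h(b_i)|\neq0.
\]
So $U$ is covered by the rational subsets $U_a$ on which $a$ is a coefficient of maximal absolute value. Let $V_a=\Spa B_a$ be the inverse image of $U_a$. The formula shows that $\prod_hh(I)B_a^\circ\subset aB_a^\circ$. The reverse inclusion holds because $a\in\prod_hh(I)$. Thus $IB_a^\circ$ is a factor of an invertible ideal, and is itself invertible. Hence $\Spf B_a^\circ$ maps to the blow-up, and $\LL$ is constant on the formal fibres of $V_a$.

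Let $F$ be a formal fibre of $U_a$. It is connected, and its inverse image in $V_a$ is a finite disjoint union of formal fibres. So $\LL|_F$ has finite monodromy. As $1+2pM_r(\Z_p)$ is torsion-free, $\LL|_F$ is constant. Lemma \ref{LemCriterion} shows that $\LL|_{U_a}$ is unramified, and we conclude by Lemma \ref{LemFormal} (3).
\end{proof}

\begin{prop}\label{PropSmooth}
Let $X$ be smooth and qcqs. A local system $\LL$ on $X$ with $\LL/2p$ trivial and $\theta_{\LL}=0$ is unramified.
\end{prop}

\begin{proof}
We may assume that $X$ is affinoid. By Temkin's altered local uniformization \cite{TemkinALU}, there is an \'etale covering $f:Y\to X$ such that $Y$ is qcqs and has a strictly semistable model. By Theorem \ref{TheoSemistable}, $f^*\LL$ is unramified.

Locally, an \'etale map is an open immersion followed by a finite \'etale map \cite[Lemma 2.2.8]{Huber}. So we can cover $Y$ by finitely many affinoids $W$, each open in a finite \'etale cover $V$ of a connected affinoid open $U\subset X$. Replace $V$ by a torsor under a finite group $H$ that surjects onto it, and $W$ by its inverse image.

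The image $U'$ of $W$ in $X$ is a quasi-compact open subset, and its inverse image in $V$ is $\bigcup_{h\in H}h(W)$. Since $\LL$ is defined on $U$, it is unramified on each $h(W)$, and hence on their union. By Lemma \ref{LemGalois}, it is unramified on each affinoid open of $U'$. The sets $U'$ cover $X$, so Lemma \ref{LemFormal} (3) finishes the proof.
\end{proof}

\subsection{Tubes around closed subspaces}

Let $Y=\Spa A$ be a reduced affinoid, and $W=\Spa B$ the closed subspace defined by a radical ideal $(f_1,\dots,f_l)$. We consider the tubes
\[
Y_n=\Spa A_n=\{|f_1|,\dots,|f_l|\le|p^n|\}.
\]
Their intersection is $W$. By compactness of the constructible topology, each open neighbourhood of $W$ contains some $Y_n$. The same holds for their inverse images in a qcqs space over $Y$.

\begin{lem}\label{LemSection}
For large $n$, the homomorphism of $\widetilde A$-algebras $\widetilde A_n\to\widetilde B$ has a section.
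\end{lem}

\begin{proof}
Let $a\in A$ lift an element of $B^\circ$. Then $\{|a|\le1\}$ is a neighbourhood of $W$, so $a\in A_n^\circ$ for large $n$. In the same way, an element of $A_n^\circ$ that is topologically nilpotent on $W$ is so on a smaller tube. Therefore $\varinjlim_n\widetilde A_n=\widetilde B$. The lemma follows because $\widetilde B$ is a finitely presented $\widetilde A$-algebra.
\end{proof}

\begin{lem}\label{LemExtend}
Let $\LL_1$ and $\LL_2$ be unramified local systems on a qcqs rigid space $Y$, and $W\subset Y$ a reduced Zariski closed subspace. Every isomorphism $\LL_1|_W\cong\LL_2|_W$ extends to an open neighbourhood of $W$.
\end{lem}

\begin{proof}
Suppose first that $Y=\Spa A$ and that both local systems come from $\Spec\widetilde A$. By Lemma \ref{LemFormal} (2), the isomorphism is defined over $\Spec\widetilde B$. Its base change along the section of Lemma \ref{LemSection} is an extension to $Y_n$.

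In general, cover $Y$ by finitely many such affinoids. The locus where two morphisms of local systems agree is a union of connected components, so it is open. Hence the local extensions agree on the overlaps once the tubes are small enough, and they glue.
\end{proof}

\subsection{The main theorem}

\begin{theo}\label{TheoMain}
Let $\LL$ be a local system on a qcqs rigid space $X$. The following are equivalent.
\begin{enumerate}
\item The geometric Sen morphism of $\LL|_{X^{\sm}}$ is zero.
\item $\LL$ is constant on some non-empty open subset of each connected component of $X^{\sm}$.
\item $\LL$ is constant in a neighbourhood of every point of $X(C)$.
\item $\LL$ is potentially unramified.
\item $\LL$ becomes unramified on the cover of $X$ parametrizing bases of $\LL/2p$.
\end{enumerate}
\end{theo}

\begin{proof}
The implications $(5)\Rightarrow(4)$ and $(3)\Rightarrow(2)$ are clear. An unramified local system is constant on formal fibres, and an \'etale map is a local isomorphism at each classical point because $C$ is algebraically closed. This gives $(4)\Rightarrow(3)$. Lemma \ref{LemIdentity} gives $(2)\Rightarrow(1)$.

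It remains to prove that $\LL$ is unramified if it satisfies (1) and is trivial modulo $2p$. We use induction on $\dim X$, the case of dimension zero being trivial. By Lemma \ref{LemFormal} (3) we may assume that $X=\Spa A$. Let $Z=\Spa B$ be the singular locus with its reduced structure, defined by $(f_1,\dots,f_l)$, and let $X_n$ be the tubes around $Z$.

\emph{Step 1: a resolution.} The ring $A$ is excellent of characteristic zero. By \cite{TemkinRes}, $\Spec A$ has a projective resolution of singularities that is an isomorphism over the regular locus. Let $\pi:X'\to X$ be its analytification. Each connected component of $X'$ meets $\pi^{-1}(X^{\sm})$. So $\theta_{\pi^*\LL}=0$ by Lemma \ref{LemIdentity}, and $\pi^*\LL$ is unramified by Proposition \ref{PropSmooth}.

\emph{Step 2: the singular locus.} Over the generic point of an irreducible component of $\Spec B$, choose a closed point of the fibre of the resolution. Its closure is generically \'etale over that component, since the characteristic is zero. It follows that $\pi$ has a section over a non-empty affinoid open of each connected component of $Z^{\sm}$. On this open $\LL$ is a pullback of $\pi^*\LL$, so it is unramified. Thus $\LL|_Z$ satisfies (2), and hence (1). By induction, $\LL|_Z$ is unramified.

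We may assume that $\LL|_Z$ comes from $\Spec\widetilde B$. Indeed, this holds on each member of the rational covering of $Z$ defined by suitable generators of the unit ideal of $B$. Lifts of these generators, together with the $f_i$, define a rational covering of $X$, and we replace $X$ by its members.

\emph{Step 3: a tube.} By Lemma \ref{LemSection}, for large $n$ there are an unramified local system $\LL_0$ on $X_n$ and an isomorphism $\alpha:\LL_0|_Z\cong\LL|_Z$. By Step 1 and Lemma \ref{LemExtend}, after increasing $n$ the isomorphism $\pi^*\alpha$ extends to
\[
\beta:\pi^*\LL_0\xrightarrow{\ \sim\ }\pi^*\LL\qquad\text{on }X'_n=\pi^{-1}(X_n).
\]
The two pullbacks of $\beta$ to $X'_n\times_XX'_n$ agree over $Z$. They therefore agree on an open neighbourhood of the inverse image of $Z$, and hence everywhere once $n$ is increased again. The proper surjection $\pi$ is a $v$-cover, and morphisms of finite \'etale covers satisfy $v$-descent \cite[Proposition 9.7 and Lemma 15.6]{Scholze}. So $\beta$ descends, and $\LL|_{X_n}\cong\LL_0$ is unramified.

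Finally, $X$ is the union of $X_n$ and the smooth affinoids $\{|f_i|\ge|p^n|\}$. On the latter, $\LL$ is unramified by Proposition \ref{PropSmooth}. We conclude by Lemma \ref{LemFormal} (3).
\end{proof}

\subsubsection{Earlier results}

Ohkubo extended Sen's theorem to complete discretely valued fields with imperfect residue field. He proved both the criterion for admissibility \cite[Theorem 2.1]{Ohkubo1} and the description of the Lie algebra \cite{Ohkubo2}. He \cite{He} studies Sen operators and Lie algebras for representations over $p$-adic varieties. The related monodromy problem for de Rham local systems is treated in \cite{DMY,Du}. These works take place over a discretely valued base field, whereas the local systems of Theorem \ref{TheoMain} need not descend to one.

Over an algebraically closed field, the closest result that we know is due to Qiu and Yu \cite{QY}. In their study of perfectoid torsors over curves, they deduce the finiteness of inertia at a type 2 point over $\C_p$ from the existence of a period matrix. They do so by adapting ramification arguments of Sen and Wewers. Corollary \ref{CorGauss} is a statement of the same kind in several variables, and we regard it as a tool. The contribution of the present paper is the global statement: one formal model carries the whole local system, in any dimension and with arbitrary singularities.

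The successive approximation by $p$-th powers in Lemma \ref{LemKummer} is a standard device in the reduction theory of $p$-cyclic covers of curves, see for instance \cite{Matignon}.

\subsection{Monodromy groups}

Every compact $p$-adic Lie group embeds in some $\GL_r(\Z_p)$ \cite[Theorem 7.19]{DDMS}. The Sen morphism of a torsor vanishes if and only if that of the local system attached to such an embedding does. We say that the torsor is potentially unramified if this local system is. By Theorem \ref{TheoMain}, this does not depend on the embedding.

Let $X$ be smooth, connected and qcqs, $\LL$ a local system on $X$, and $x\in X(C)$. For a connected quasi-compact open $U\ni x$, let $\widetilde U\to U$ be the connected torsor under the monodromy group $G_U$. Let $\fr s_U$ be the smallest subspace of $\fr g_U=\Lie G_U$ such that $\theta_{\widetilde U}$ is a section of $\fr s_U\otimes\Oh\otimes\Omega^1$. It is stable under $G_U$ because $\theta_{\widetilde U}$ is invariant. Put $\fr g_x=\bigcap_U\fr g_U$.

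\begin{theo}\label{TheoLie}
\begin{enumerate}
\item For a closed normal subgroup $N\subset G_X$, the torsor $\widetilde X/N$ is potentially unramified if and only if $\fr s_X\subset\Lie N$.
\item The conjugates of $\fr g_x$ under $G_X$ span $\fr s_X$.
\item For all sufficiently small $U$ one has $\fr g_x=\fr g_U=\fr s_U$.
\end{enumerate}
\end{theo}

\begin{proof}
By functoriality, the Sen morphism of $\widetilde X/N$ vanishes if and only if $\fr s_X\subset\Lie N$. So (1) follows from Theorem \ref{TheoMain}.

For dimension reasons, $\fr g_U=\fr g_x$ for all sufficiently small $U$. Let $\fr n\subset\fr g_X$ be a subspace stable under $G_X$. It is an ideal, and it is the Lie algebra of a closed normal subgroup $N$: take the exponential of the intersection of $\fr n$ with a small $G_X$-stable lattice. We have $\fr g_x\subset\fr n$ if and only if $\widetilde X/N$ has finite monodromy near $x$. Since finite \'etale covers split near $x$, this holds if and only if $\widetilde X/N$ is trivial near $x$. By Theorem \ref{TheoMain} and (1), this is equivalent to $\fr s_X\subset\fr n$. We obtain (2).

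Finally, apply (2) to a neighbourhood $U$ with $\fr g_U=\fr g_x$. This gives (3).
\end{proof}

\begin{cor}
Suppose that $\fr g_X$ is simple. Then either $\LL$ is potentially unramified, or $\LL$ has infinite monodromy on every non-empty connected open subset of $X$. In the second case, the conjugates of $\fr g_x$ span $\fr g_X$ for every $x\in X(C)$.
\end{cor}

\begin{proof}
The ideal $\fr s_X$ is either zero or $\fr g_X$. Apply parts (1) and (2) of Theorem \ref{TheoLie}, and note that every non-empty open subset contains a classical point.
\end{proof}

\end{document}
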